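\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\tr}{\mathrm{tr}}

\title[Zeros of solutions of linear differential systems]{A nearly sharp bound on the number of intersection points of a trajectory of a linear differential system with a hyperplane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a trajectory of a linear differential system of dimension $n$, whose matrix is a polynomial of degree $m$ with trace norm at most $M$ on the disc of radius two, either lies in a given hyperplane through the origin or meets it $O((n^2m+M)\log^2 n\,\log\log n)$ times over the unit disc. This improves a double exponential bound of A. Grigoriev and S. Yakovenko. We also show that our bound is sharp in all parameters up to the logarithmic factors. The main tool is a Schwarz lemma for the Cauchy kernel of a differential operator.
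\end{abstract}
\maketitle

\section{Introduction}

Many counting questions in the theory of limit cycles and in transcendental number theory ask how often a solution of a linear differential equation can vanish. For a scalar equation with leading coefficient one, a classical theorem of de la Vall\'ee Poussin gives a bound in terms of the order and the size of the coefficients. Nothing similar holds for a system $Y'=A(z)Y$. Indeed, D. Novikov~\cite{N} found $2\times 2$ systems with bounded polynomial coefficients for which a component of a solution has arbitrarily many zeros. A bound must therefore involve the degree $m$ of $A$, besides its dimension $n$ and its size. The first such bound, due to D. Novikov and S. Yakovenko~\cite{NY}, is a tower of exponentials. A. Grigoriev~\cite{G} reduced it to a double exponential. His result was refined by S. Yakovenko~\cite{Y}, who showed that if the matrix coefficients of $A$ have norm at most $M$, then a linear combination of the components of a solution has at most $\max(M,2)^{2^{O(n^2m)}}$ isolated zeros in the unit disc. It is remarked in~\cite{Y} that this is probably far from the truth, but it is the best bound for general polynomial systems that we know of in the literature. Double exponential bounds were later obtained for Fuchsian systems~\cite{BY} and for Abelian integrals~\cite{BNY}, and a polynomial bound for Abelian integrals has just been announced~\cite{P}. Sharp estimates with constants depending on the equations are given in~\cite{BS} for vector fields defined over number fields. The multiplicity of a single zero is much better understood: a Wronskian argument bounds it by $O(n^2m)$ (compare~\cite{BB}). We show that the number of zeros obeys almost the same bound.

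Let $D_\rho$ denote the closed disc $|z|\leq \rho$. We measure a matrix by its trace norm $\|A\|_{\tr}$, the sum of its singular values. It is at most the sum of the absolute values of the entries, and at most $n$ times the operator norm. Set
$$\ell(n)=(\log n)^2\log\log(3n).$$
The letter $C$ stands for absolute constants, which may change from one formula to the next.

\begin{theorem}\label{MainTh}
Let $n\geq 2$, $m\geq 1$ and $k\geq 0$. Let $A$ be an $n\times n$ matrix of complex polynomials of degree at most $m$ such that $\|A(z)\|_{\tr}\leq M$ on $D_2$. Let $Y$ be a solution of $Y'=AY$ and let $p$ be a row of $n$ polynomials of degree at most $k$. If the function $f=pY$ does not vanish identically, then it has at most
$$C\,(n^2m+nk+M)\,\ell(n)$$
zeros in $D_1$, counted with multiplicities. The same holds if $A=B/q$, where the matrix $B$ and the scalar $q$ are polynomials of degree at most $m$ and $q$ has no zero in $D_3$.
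\end{theorem}

Intersections with a hyperplane correspond to $k=0$. Corollary~\ref{C:unit} treats the setting of~\cite{Y}, where $A$ is only controlled on the unit disc. None of the three terms in Theorem~\ref{MainTh} can be improved.

\begin{theorem}\label{T:optimal}
For all $n\geq 2$, $m\geq 1$, $k\geq 0$ and $M>0$, there are real polynomial data $A$, $p$ as in Theorem~\ref{MainTh} and a real solution $Y$ such that $pY$ is not identically zero and has at least $(n^2m+nk+M)/18$ distinct zeros in $[-1,1]$.
\end{theorem}

The maximal number of zeros is thus determined up to the factor $\ell(n)$. We do not know whether this factor can be removed.

The proof of Theorem~\ref{MainTh} starts with the choice of a basis $f_1,f_2,\ldots$ of the space of functions $pY$ whose Wronskians $W_j=W(f_1,\ldots,f_j)$ all behave like polynomials of degree $O(n^2m+nk+M)$. The generalizations of Descartes' rule due to M. Voorhoeve and A. J. van der Poorten~\cite{VP} and to P. Koiran, N. Portier and S. Tavenas~\cite{KPT} bound the number of zeros of a linear combination by a \emph{sum} over these Wronskians. Such a sum is of order $n^3m$ here. Our main step is to replace the sum by a \emph{maximum}. We write $\|h\|_\rho$ for the maximum of $|h|$ on $D_\rho$.

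\begin{theorem}\label{T:Wronskian}
Let $f_1,\ldots,f_n$, with $n\geq 2$, be linearly independent functions holomorphic in a neighbourhood of $D_2$. Assume that $\|W_j\|_2\leq e^N\|W_j\|_1$ for $j=1,\ldots,n$. Then every non-zero linear combination of $f_1,\ldots,f_n$ has at most $C(N+n)\,\ell(n)$ zeros in $D_1$, counted with multiplicities.
\end{theorem}

To prove this, we factor the differential operator annihilating the $f_j$ and reassemble it from blocks of orders $1,2,4,\ldots$. Joining two blocks adds an error of size about $N$ to the logarithm of the Cauchy kernel, and these errors would normally add up to $nN$. A Schwarz lemma (Proposition~\ref{P:Schwarz}) turns each error into one proportional to the distance between the two arguments of the kernel. Errors of the latter kind do not add up when blocks are joined.

\section{Preliminary results}

We begin with two standard facts on holomorphic functions.

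\begin{lemma}\label{L:Jensen}
Let $1\leq\rho<R$ and let $h\not\equiv 0$ be holomorphic near $D_R$. Then $h$ has at most $c\log(\|h\|_R/\|h\|_1)$ zeros in $D_\rho$, counted with multiplicities, where $c$ depends only on $\rho$ and $R$.
\end{lemma}
\begin{proof}
Let $a_1,\ldots,a_s$ be these zeros and write
\begin{equation}\label{E:Blaschke}
h(y)=g(y)\prod_{i=1}^s\frac{R(y-a_i)}{R^2-\bar a_iy}.
\end{equation}
We have $\|g\|_R=\|h\|_R$, and on $D_1$ each factor of the product has modulus at most some $\theta=\theta(\rho,R)<1$. Hence $\|h\|_1\leq\theta^s\|h\|_R$.
\end{proof}

\begin{lemma}\label{L:minmod}
Let $h$ be holomorphic near $D_2$, with $\|h\|_2=1$ and $\|h\|_1\geq e^{-N}$. Let $a_1,\ldots,a_s$ be its zeros in $D_{15/8}$. Then $s\leq CN$, and for $y\in D_{7/4}$ we have
$$\log\frac1{|h(y)|}\leq CN+\sum_{i=1}^s\log^+\frac1{|y-a_i|}\quad\mbox{and}\quad
\left|\frac{h'(y)}{h(y)}\right|\leq CN+\sum_{i=1}^s\frac1{|y-a_i|}.$$
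\end{lemma}
\begin{proof}
The bound on $s$ is Lemma~\ref{L:Jensen}. Use \eqref{E:Blaschke} with $R=2$. The function $-\log|g|$ is non-negative and harmonic inside $D_{15/8}$, and it is at most $N$ at some point of $D_1$. By Harnack's inequality, this function and its gradient are bounded by $CN$ on $D_{7/4}$. On the same disc, the $i$-th factor of the product has modulus at least $|y-a_i|/4$, and its logarithmic derivative has modulus at most $C+1/|y-a_i|$.
\end{proof}

By a \emph{kernel of order $r\geq 1$} we mean a function of the form
$$K(z,w)=\kappa(z,w)\,\frac{(z-w)^{r-1}}{(r-1)!},$$
where $\kappa$ is holomorphic near $D_2\times D_2$. We call $\kappa$ the \emph{reduced kernel}. Put $\tau_0=1$ and
$$\tau_j=\det\bigl(\partial_z^\alpha\partial_w^\beta K\bigr)_{0\leq\alpha,\beta<j},\quad j=1,\ldots,r.$$
Jacobi's identity for the last two rows and columns of $\tau_{j+1}$ gives the Toda equations, in the form which goes back to Darboux:
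\begin{equation}\label{E:Toda}
\tau_j\,\partial_z\partial_w\tau_j-\partial_z\tau_j\,\partial_w\tau_j=\tau_{j-1}\tau_{j+1},\quad 0<j<r.
\end{equation}
When $\kappa=1$, an induction using \eqref{E:Toda} shows that $\tau_j=\gamma_j(z-w)^{j(r-j)}$, where $\gamma_j=\prod_{i=0}^{j-1}i!/(r-1-i)!$. Note that
\begin{equation}\label{E:gamma}
\gamma_0=\gamma_r=1,\qquad \gamma_j\geq r^{-rj},\qquad \gamma_{j-1}\gamma_{j+1}=j(r-j)\gamma_j^2.
\end{equation}
For a general kernel we define
$$\sigma_j(z,w)=\frac{\tau_j(z,w)}{\gamma_j\,(z-w)^{j(r-j)}},$$
so that $\sigma_0=1$, $\sigma_1=\kappa$ and $\sigma_r=\tau_r$.

\begin{lemma}\label{L:sigma}
The functions $\sigma_j$ are holomorphic and $\sigma_j(z,z)=\kappa(z,z)^j$. Assume moreover that $r\geq 2$, that $0<\eta\leq 1\leq\rho\leq 2$, and that for some $T,E\geq 0$ we have
\begin{equation}\label{E:hyp}
\log|\kappa(z,w)|\leq T|z-w|+E\quad\mbox{for all } z,w\in D_\rho.
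\end{equation}
Then $\log|\sigma_j(z,w)|\leq j\,(T|z-w|+E')$ for all $z,w\in D_{\rho-\eta/2}$, where
\begin{equation}\label{E:Eprime}
E'=E+Cr\log\frac{r(T+1)}{\eta}.
\end{equation}
\end{lemma}
\begin{proof}
We have $\gamma_j\sigma_j=\det(S_{\alpha\beta})_{0\leq\alpha,\beta<j}$, where
$$S_{\alpha\beta}=(z-w)^{\alpha+\beta-r+1}\,\partial_z^\alpha\partial_w^\beta K.$$
By Leibniz's rule $S_{\alpha\beta}$ is holomorphic, and every term in which $\kappa$ is differentiated vanishes on the diagonal. The value of $S_{\alpha\beta}$ at $(z,z)$ is therefore $\kappa(z,z)$ times its value for the reduced kernel $1$. This proves the first assertion.

Let $z\neq w$ be in $D_{\rho-\eta/2}$ and put $\epsilon=\eta/(8(T+1))$. Consider the polydisc with centre $(z,w)$ and radius $\epsilon|z-w|\leq\eta/(2(T+1))$. It is contained in $D_\rho\times D_\rho$, and on it \eqref{E:hyp} gives $|K|\leq(2|z-w|)^{r-1}e^{T|z-w|+E+1}$. By Cauchy's inequalities,
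$$|S_{\alpha\beta}(z,w)|\leq 2^r(r/\epsilon)^{2r}e^{T|z-w|+E+1}\quad\mbox{for }\alpha,\beta<r.$$
The determinant has at most $r^j$ terms, and we conclude with \eqref{E:gamma}.
\end{proof}

The next result is our Schwarz lemma. Its proof restricts \eqref{E:Toda} to pairs of points which are symmetric with respect to a line, and then uses a maximum principle in the manner of Ahlfors. Maximum principles for Toda systems are familiar in the theory of cyclic Higgs bundles, see~\cite{DL,LM}.

\begin{proposition}\label{P:Schwarz}
Let $K$ be a kernel of order $r\geq 2$ satisfying \eqref{E:hyp}, with $0<\eta\leq1\leq\rho\leq 2$ and $T,E\geq0$. Assume that $|\kappa(z,z)|\leq 1$ and $|\tau_r(z,w)|\leq 1$ for all $z,w\in D_\rho$. Then, with $E'$ given by \eqref{E:Eprime},
$$\log|\kappa(z,w)|\leq\Bigl(T+\frac{3E'}{\eta}\Bigr)|z-w|\quad\mbox{for all } z,w\in D_{\rho-\eta}.$$
\end{proposition}
\begin{proof}
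Fix distinct points $z_0,w_0\in D_{\rho-\eta}$ and put $s=\eta/2$. If $|z_0-w_0|\geq s$, the claim follows from \eqref{E:hyp}. Assume that $|z_0-w_0|<s$. Let $\Omega$ be the half-disc of all $\zeta=x+iy$ with $|\zeta|\leq s$ and $y\geq 0$. For $\zeta\in\Omega$ set
$$z=\frac{z_0+w_0}2+\omega\zeta,\qquad w=\frac{z_0+w_0}2+\omega\bar\zeta,\qquad\mbox{where }\ \omega=\frac{z_0-w_0}{i\,|z_0-w_0|}.$$
Then $z,w\in D_{\rho-\eta/2}$ and $|z-w|=2y$. The pair $(z_0,w_0)$ corresponds to $\zeta_0=i|z_0-w_0|/2$. The functions $u_j(\zeta)=\log|\sigma_j(z,w)|$ are upper semicontinuous on $\Omega$, with values in $[-\infty,+\infty[$.

Let $0<j<r$. At an interior point of $\Omega$ where $\sigma_j\neq 0$, equation \eqref{E:Toda} gives
$$\Delta\log|\tau_j|=4\operatorname{Re}\Bigl(\omega^2\,\frac{\tau_{j-1}\tau_{j+1}}{\tau_j^2}\Bigr)\geq-4\,\Bigl|\frac{\tau_{j-1}\tau_{j+1}}{\tau_j^2}\Bigr|,$$
where $\Delta$ is the Laplacian in $\zeta$. Using \eqref{E:gamma} and $\Delta\log y=-1/y^2$, we get
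\begin{equation}\label{E:subsolution}
\Delta u_j\geq\frac{j(r-j)}{y^2}\bigl(1-e^{u_{j-1}+u_{j+1}-2u_j}\bigr).
\end{equation}
We compare $u_j$ with $jH$, where
$$H(\zeta)=2Ty+\frac{E'}{s^2}\,(x^2-2y^2+3sy).$$
This function is non-negative on $\Omega$ and satisfies $\Delta H<0$. On the half-circle we have $x^2-2y^2+3sy=s^2+3y(s-y)\geq s^2$, so that $u_j\leq jH$ there by Lemma~\ref{L:sigma}. On the diameter, $u_j=j\log|\kappa(z,z)|\leq0\leq jH$. Finally, $u_0=0$ and $u_r\leq 0\leq rH$ on all of $\Omega$.

Suppose that the maximum of $u_j(\zeta)-jH(\zeta)$ over $0\leq j\leq r$ and $\zeta\in\Omega$ is positive. It is then attained for some $0<j<r$ at an interior point $\zeta$ where $\sigma_j\neq0$. Maximality with respect to $j$ gives $u_{j-1}+u_{j+1}-2u_j\leq 0$ at $\zeta$. By \eqref{E:subsolution} we obtain $\Delta(u_j-jH)>0$ at $\zeta$, which is impossible at a local maximum. Hence $u_1\leq H$ on $\Omega$. It remains to note that $H(\zeta_0)\leq(T+3E'/\eta)|z_0-w_0|$.
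\end{proof}

We now introduce the kernels to which this will be applied. Let $f_1,\ldots,f_n$ be as in Theorem~\ref{T:Wronskian} and put $W_0=1$. The operator $\calL_ju=W(f_1,\ldots,f_j,u)/W_j$ has order $j$ and leading coefficient one. Recall the Frobenius factorization
\begin{equation}\label{E:Frobenius}
\calL_j=(\partial-\lambda_j)\cdots(\partial-\lambda_1),\qquad \lambda_j=\frac{W_j'}{W_j}-\frac{W_{j-1}'}{W_{j-1}}.
\end{equation}
For $0\leq a<b\leq n$ and $r=b-a$, set $\calL_{ab}=(\partial-\lambda_b)\cdots(\partial-\lambda_{a+1})$. If $w$ is not a zero of $W_1\cdots W_n$, let $G_{ab}(\cdot,w)$ be the Cauchy kernel of $\calL_{ab}$, that is, the solution of $\calL_{ab}u=0$ of the form $(z-w)^{r-1}/(r-1)!+O((z-w)^r)$. Define
$$K_{ab}(z,w)=W_a(z)\,G_{ab}(z,w)\,W_b(w).$$

\begin{lemma}\label{L:kernels}
The function $K_{ab}$ extends to a kernel of order $r=b-a$. Its reduced kernel $\kappa_{ab}$ and its determinant $\tau_r$ satisfy
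$$\kappa_{ab}(z,z)=W_a(z)W_b(z),\qquad\tau_r(z,w)=W_a(z)^{r-1}W_b(z)\,W_a(w)W_b(w)^{r-1}.$$
Moreover, if $a<b<c$ and the segment $[w,z]$ contains no zero of $W_b$, then
\begin{equation}\label{E:convolution}
K_{ac}(z,w)=\int_{[w,z]}K_{ab}(z,y)\,K_{bc}(y,w)\,\frac{dy}{W_b(y)^2}.
\end{equation}
\end{lemma}
\begin{proof}
By Cramer's rule, $K_{0b}(z,w)=\sum_{i=1}^bf_i(z)v_i(w)$, where $v_i$ is up to sign the Wronskian of $f_1,\ldots,f_b$ with $f_i$ omitted. Comparing initial conditions, we find $G_{ab}=\calL_aG_{0b}$, the operator acting on $z$. Hence
$$K_{ab}(z,w)=\sum_{i=a+1}^bW(f_1,\ldots,f_a,f_i)(z)\,v_i(w).$$
So $K_{ab}$ is holomorphic, and the expansion of $G_{ab}$ at $z=w$ shows that it is a kernel of order $r$ with $\kappa_{ab}(z,z)=W_a(z)W_b(z)$.

The last sum has $r$ terms. Thus $\tau_r(z,w)=U(z)V(w)$, where $U$ is the Wronskian of the functions $W_a\calL_af_i$ and $V$ that of the $v_i$, for $a<i\leq b$. In the determinant $W_b$, replace the derivatives of orders $a,\ldots,b-1$ by $\calL_a,\partial\calL_a,\ldots,\partial^{r-1}\calL_a$. This does not change the determinant and makes it block triangular, so $W_b=W_a\,W(\calL_af_{a+1},\ldots,\calL_af_b)$. It follows that $U=W_a^{r-1}W_b$. Lemma~\ref{L:sigma} gives $UV=(W_aW_b)^r$, whence $V=W_aW_b^{r-1}$.

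Finally, $u=G_{ac}(\cdot,w)$ satisfies $\calL_{ab}u=G_{bc}(\cdot,w)$ and vanishes to order at least $b-a$ at $w$. Variation of constants gives $G_{ac}(z,w)=\int_w^zG_{ab}(z,y)G_{bc}(y,w)\,dy$ when $z,w$ are close to a point where no $W_j$ vanishes. This is \eqref{E:convolution} for such pairs. Both sides of \eqref{E:convolution} are holomorphic on the set of pairs whose segment avoids the zeros of $W_b$. This set is connected, since each such segment can be shrunk to one of its endpoints. So \eqref{E:convolution} holds on the whole set.
\end{proof}

\begin{lemma}\label{L:gluing}
Let $0\leq a<b<c\leq n$, $0<\eta\leq 1\leq\rho\leq7/4$ and $T\geq0$. Assume that $\|W_b\|_2=1$, that $\|W_b\|_1\geq e^{-N}$, and that $\log|\kappa_{ab}(z,w)|$ and $\log|\kappa_{bc}(z,w)|$ are at most $T|z-w|$ for all $z,w\in D_\rho$. Then
$$\log|\kappa_{ac}(z,w)|\leq T|z-w|+CN\log(2/\eta)\quad\mbox{for all } z,w\in D_{\rho-\eta}.$$
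\end{lemma}
\begin{proof}
We may assume $z\neq w$. For $|t|=\eta$, let $I_t\subset D_\rho$ be the segment $[w+t,z+t]$. For all but finitely many $t$, it contains no zero of $W_b$. We insert the hypotheses in \eqref{E:convolution} and use the identity
$$\int_0^d\frac{(d-x)^{b-a-1}}{(b-a-1)!}\,\frac{x^{c-b-1}}{(c-b-1)!}\,dx=\frac{d^{\,c-a-1}}{(c-a-1)!}$$
with $d=|z-w|$. The two exponential factors multiply to $e^{Td}$. Together with Lemma~\ref{L:minmod} for $h=W_b$, this gives
$$\log|\kappa_{ac}(z+t,w+t)|\leq T|z-w|+CN+2\sum_{i=1}^s\log^+\frac1{\operatorname{dist}(a_i,I_t)},$$
where $s\leq CN$.

Parametrize the circle $|t|=\eta$ by the angle $\theta$ between $t$ and $z-w$. The distance from $a_i$ to the line containing $I_t$ is $\eta|d_i-\sin\theta|$ for some real number $d_i$. The mean value of $\log^+(1/|d_i-\sin\theta|)$ is at most $\log 6$. Indeed, it is zero if $|d_i|>2$. Otherwise $|d_i-\sin\theta|\leq3$, while the mean value of $\log|d_i-\sin\theta|$ is at least $-\log 2$ by Jensen's formula. The mean value of the right-hand side above is therefore at most $T|z-w|+CN\log(2/\eta)$. The left-hand side is subharmonic on the disc $|t|\leq\eta$, and the lemma follows.
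\end{proof}

\section{Proof of Theorem~\ref{MainTh}}

We first prove Theorem~\ref{T:Wronskian}. Replacing $N$ by $N+n$, we may assume that $N\geq n$. Multiplying $f_1,\ldots,f_n$ successively by constants, we may also assume that $\|W_j\|_2=1$ for all $j$. By Lemma~\ref{L:kernels}, every kernel $K_{ab}$ then satisfies $|\kappa_{ab}(z,z)|\leq1$ and $|\tau_{b-a}|\leq 1$.

\begin{lemma}\label{L:growth}
There is a number $T\leq CN\ell(n)$ such that $\log|\kappa_{ac}(z,w)|\leq T|z-w|$ for all $0\leq a<c\leq n$ and all $z,w\in D_{3/2}$.
\end{lemma}
\begin{proof}
Put $L=\lceil\log_2n\rceil$, $\eta=1/(8L)$ and $\rho_l=7/4-2l\eta$, so that $\rho_L=3/2$. Define $T_0=0$ and
\begin{equation}\label{E:recursion}
T_l=T_{l-1}+C_1L\Bigl(N\log(2L)+2^l\log\bigl(n(T_{l-1}+1)\bigr)\Bigr),\quad l=1,\ldots,L,
\end{equation}
where $C_1\geq1$ is a large absolute constant. We show by induction on $l$ that
\begin{equation}\label{E:induction}
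\log|\kappa_{ac}(z,w)|\leq T_l|z-w|\quad\mbox{if } c-a\leq 2^l \mbox{ and } z,w\in D_{\rho_l}.
\end{equation}
If $c-a=1$, then $\kappa_{ac}(z,w)=W_c(z)W_a(w)$ has modulus at most one. This settles the case $l=0$. Let $l\geq1$ and $2\leq c-a\leq 2^l$. Choose $b$ strictly between $a$ and $c$ such that $b-a$ and $c-b$ are at most $2^{l-1}$. By the induction hypothesis and Lemma~\ref{L:gluing}, the kernel $K_{ac}$ satisfies \eqref{E:hyp} with $\rho=\rho_{l-1}-\eta$, $T=T_{l-1}$ and $E=CN\log(2L)$. Since $c-a\leq\min(2^l,n)$ and $1/\eta\leq 8n$, the number \eqref{E:Eprime} satisfies
$$E'\leq CN\log(2L)+C\,2^l\log\bigl(n(T_{l-1}+1)\bigr).$$
Proposition~\ref{P:Schwarz} now gives \eqref{E:induction}, provided $C_1$ is large enough.

Let $T=T_L$. Summing \eqref{E:recursion} and using $2+4+\cdots+2^L\leq4n$, we get
$$T\leq C_1NL^2\log(2L)+4C_1nL\log\bigl(n(T+1)\bigr).$$
With $Q=8C_1nL$ we have $\log(n(T+1))\leq\log(nQ)+(T+1)/Q$. The last term of the previous inequality is thus at most $CnL^2+(T+1)/2$. Since $n\leq N$, we conclude that $T\leq CNL^2\log(2L)\leq CN\ell(n)$.
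\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Wronskian}]
Let $a_{j,i}$ be the zeros of $W_j$ in $D_{15/8}$. There are at most $CN$ of them for each $j$. For every $a\in\C$, the mean value of $1/|w-a|$ over $w\in D_{1/2}$ is at most $4$. So we can choose $w\in D_{1/2}$ such that
\begin{equation}\label{E:goodpoint}
\sum_{j,i}\frac1{|w-a_{j,i}|}\leq C_2nN,
\end{equation}
with an absolute constant $C_2\geq 1$. Every linear combination $f$ of $f_1,\ldots,f_n$ satisfies
\begin{equation}\label{E:Taylor}
f(z)=\sum_{j=1}^n(\calL_{j-1}f)(w)\,G_{0j}(z,w)=\sum_{j=1}^n(\calL_{j-1}f)(w)\,\frac{K_{0j}(z,w)}{W_j(w)}.
\end{equation}
Indeed, both sides are annihilated by $\calL_n$, and their images under $\calL_0,\ldots,\calL_{n-1}$ agree at $w$. We estimate the three factors of each term.

First, Lemma~\ref{L:growth} gives $|K_{0j}(z,w)|\leq e^{3T+3}$ for $z\in D_{3/2}$. Next, Lemma~\ref{L:minmod}, formula \eqref{E:goodpoint} and the inequality $\log^+x\leq\log n+x/n$ give
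$$\log\frac1{|W_j(w)|}\leq CN\log n.$$
Finally, let $\delta=1/(2C_2nN)$. The disc $|y-w|\leq\delta$ lies in $D_1$, and on it $|y-a_{j,i}|\geq|w-a_{j,i}|/2$ by \eqref{E:goodpoint}. Hence $|\lambda_j|\leq CnN$ on this disc, by Lemma~\ref{L:minmod}. We apply the factors of \eqref{E:Frobenius} to $f$ one at a time, using Cauchy's inequality and decreasing the radius by $\delta/n$ at each step. This yields
$$|(\calL_{j-1}f)(w)|\leq(Cn^2N)^n\|f\|_1.$$
Note that $n\log(Cn^2N)\leq Cn\log n+N$. Now \eqref{E:Taylor} gives $\|f\|_{3/2}\leq e^{CN\ell(n)}\|f\|_1$, and we conclude with Lemma~\ref{L:Jensen}.
\end{proof}

We turn to Theorem~\ref{MainTh}. Write $A=B/q$, with $q=1$ in the polynomial case. Let $\mathcal V$ be the space of all functions $pY$, where $Y$ runs over the solutions of $Y'=AY$, and let $\nu$ be its dimension. We have $1\leq\nu\leq n$. As in~\cite{G,Y}, we express the derivatives of $pY$ as linear forms in $Y$.

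\begin{lemma}\label{L:basis}
The space $\mathcal V$ has a basis $f_1,\ldots,f_\nu$ whose Wronskians satisfy $\|W_j\|_2\leq e^N\|W_j\|_1$ for $j=1,\ldots,\nu$, with $N=C(n^2m+nk+M)$.
\end{lemma}
\begin{proof}
Define rows of polynomials by $P_0=p$ and $P_{i+1}=qP_i'-iq'P_i+P_iB$. Then $\deg P_i\leq k+im$ and $(pY)^{(i)}=q^{-i}P_iY$ for every solution $Y$. Let $\Phi$ be the fundamental matrix with $\Phi(0)=\mathrm{Id}$, and set $\Pi_j=P_0\wedge\cdots\wedge P_{j-1}$. If $e_1,\ldots,e_\nu\in\C^n$ and $f_i=p\,\Phi e_i$, then
\begin{equation}\label{E:Wronskian}
W_j=q^{-j(j-1)/2}\,\bigl\langle\Pi_j,\ (\Lambda^j\Phi)(e_1\wedge\cdots\wedge e_j)\bigr\rangle.
\end{equation}
In particular $\Pi_j\not\equiv0$ for $j\leq\nu$. We use the standard Hermitian norms on exterior powers. As $\Pi_j$ is a polynomial of degree at most $nk+n^2m$, we have
\begin{equation}\label{E:Bernstein}
\|\Pi_j\|_2\leq2^{nk+n^2m}\|\Pi_j\|_1.
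\end{equation}
The derivation of $\Lambda^j\C^n$ induced by a matrix of rank one is a contraction followed by an exterior product, so its norm is at most the norm of that matrix. By the singular value decomposition, the derivation induced by $A(z)$ has norm at most $\|A(z)\|_{\tr}$. Gronwall's inequality then gives, for the operator norm,
\begin{equation}\label{E:Gronwall}
\|(\Lambda^j\Phi(z))^{\pm1}\|\leq e^{2M}\quad\mbox{for } z\in D_2.
\end{equation}

Choose $z_j\in D_1$ with $|\Pi_j(z_j)|=\|\Pi_j\|_1$, and let $\xi_j=\Pi_j(z_j)\circ\Lambda^j\Phi(z_j)$. This is a decomposable $j$-form, and $|\xi_j|\geq e^{-2M}\|\Pi_j\|_1$. Now take $e_1,\ldots,e_\nu$ independent and uniformly distributed on the unit sphere of $\C^n$, and set
$$X_j=\log\frac{|\xi_j|}{|\xi_j(e_1\wedge\cdots\wedge e_j)|}\geq0.$$
Then $e^{-X_j}$ is the modulus of the determinant of the orthogonal projections of $e_1,\ldots,e_j$ to a fixed subspace of dimension $j$. By Gram--Schmidt orthogonalization it is a product of $j$ factors, distributed as the lengths of the projections of a random unit vector to subspaces of dimensions $d=j,j-1,\ldots,1$. For $d<n$, the square of such a length has the beta distribution with parameters $d$ and $n-d$, and the expectation of its logarithm is $-\sum_{i=d}^{n-1}1/i$. For $d=n$ the length is one. Hence the expectation of $X_j$ is
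$$\frac12\sum_{d=1}^j\sum_{i=d}^{n-1}\frac1i\leq\frac n2.$$
We can thus fix unit vectors $e_1,\ldots,e_\nu$ with $X_1+\cdots+X_\nu\leq n^2$, and then $X_j\leq n^2$ for each $j$. For this choice, \eqref{E:Wronskian} and \eqref{E:Gronwall} give
$$\|W_j\|_1\geq|q(z_j)|^{-j(j-1)/2}e^{-n^2-2M}\|\Pi_j\|_1,$$
$$\|W_j\|_2\leq\bigl(\min_{D_2}|q|\bigr)^{-j(j-1)/2}e^{2M}\|\Pi_j\|_2.$$
In particular $W_\nu\not\equiv0$, so the $f_i$ form a basis of $\mathcal V$. Since $q$ has no zero in $D_3$, we have $\max_{D_2}|q|\leq5^m\min_{D_2}|q|$. The lemma follows from \eqref{E:Bernstein}.
\end{proof}

If $\nu\geq2$, Theorem~\ref{MainTh} follows from Lemma~\ref{L:basis} and Theorem~\ref{T:Wronskian}. If $\nu=1$, then $f$ is a multiple of $W_1$ and we use Lemma~\ref{L:Jensen} instead. This completes the proof of Theorem~\ref{MainTh}.

\begin{corollary}\label{C:unit}
Keep the notations of Theorem~\ref{MainTh}, with $A$ polynomial, but assume only that $\|A(z)\|_{\tr}\leq M$ on $D_1$. Put $Z=(n^2m+nk+M)\,\ell(n)$. If $f\not\equiv0$, then $f$ has at most $CZ\log(2m)$ zeros in $[-1,1]$ and at most $CZm$ zeros in $D_1$.
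\end{corollary}
\begin{proof}
The maximum principle for $z^mA(1/z)$ gives $\|A(z)\|_{\tr}\leq3M$ on $D_{1+1/m}$. For $x\in D_1$, let $\rho(x)=(1+1/m-|x|)/2\leq1$. After the substitution $z=x+\rho(x)\zeta$, Theorem~\ref{MainTh} shows that $f$ has at most $CZ$ zeros in the disc with centre $x$ and radius $\rho(x)$. For an integer $i$ with $1\leq2^i\leq2m$, the set of $x\in D_1$ with $2^{i-1}\leq m\rho(x)\leq2^i$ is covered by $Cm2^{-i}$ such discs, and its real points by $C$ of them. It remains to sum over $i$.
\end{proof}

\section{Optimality}

We prove Theorem~\ref{T:optimal} by giving one example for each of the terms $M$, $nk$ and $n^2m$. We shall use the fact that a real vector space of functions of dimension $d$ contains a non-zero function vanishing at $d-1$ prescribed points of $[-1,1]$.

For the first term, take $y_1'=\frac M2y_2$, $y_2'=-\frac M2y_1$ and $y_i'=0$ for $i>2$. The matrix has trace norm $M$, and $y_1=\sin(Mz/2)$ has at least $M/\pi-1$ zeros in $[-1,1]$.

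For the second term, take the diagonal matrix with entries $\epsilon,2\epsilon,\ldots,n\epsilon$, where $\epsilon>0$ is small. The functions $\sum_{j=1}^np_j(z)e^{j\epsilon z}$ with $p_j\in\R[z]$ and $\deg p_j\leq k$ form a space of dimension $n(k+1)$. This gives $n(k+1)-1$ zeros.

For the main term, write $n=n_1+n_2$ with $n_1=\lfloor n/2\rfloor$, and consider the block triangular system
\begin{equation}\label{E:example}
\begin{aligned}
y_a'&=\epsilon a z^my_a+\sum_{b=1}^{n_2}\Bigl(\sum_{l=0}^{m-1}c_{abl}z^l\Bigr)x_b,& a&=1,\ldots,n_1,\\
x_b'&=-\epsilon bz^mx_b,& b&=1,\ldots,n_2,
\end{aligned}
\end{equation}
with real coefficients $c_{abl}$ and initial conditions $y_a(0)=0$, $x_b(0)=1$. We fix $\epsilon>0$ so small that the diagonal part of the matrix has trace norm at most $M/2$ on $D_2$. With $s(z)=z^{m+1}/(m+1)$, the function $f=y_1+\cdots+y_{n_1}$ is equal to $\sum c_{abl}F_{abl}$, where
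$$F_{abl}(z)=e^{\epsilon as(z)}\int_0^zt^le^{-\epsilon(a+b)s(t)}\,dt.$$

\begin{lemma}\label{L:independent}
The $n_1n_2m$ functions $F_{abl}$ are linearly independent.
\end{lemma}
\begin{proof}
All exponents in the Taylor series of $F_{abl}$ are congruent to $l+1$ modulo $m+1$. So it suffices to consider a relation $\sum_{a,b}c_{ab}F_{abl}=0$ with $l$ fixed. Put $\alpha=(l+1)/(m+1)$, so that $0<\alpha<1$. For $z>0$ we take $s=s(z)$ as a new variable. Up to a positive factor independent of $a$ and $b$, the function $F_{abl}$ becomes $\int_0^se^{\epsilon a(s-u)}u^{\alpha-1}e^{-\epsilon bu}\,du$. Taking Laplace transforms, we get
$$\sum_{b=1}^{n_2}(\lambda+\epsilon b)^{-\alpha}\sum_{a=1}^{n_1}\frac{c_{ab}}{\lambda-\epsilon a}=0$$
for large $\lambda$. Analytic continuation along a loop around the single point $-\epsilon b$ multiplies the $b$-th term by $e^{-2\pi i\alpha}\neq1$ and leaves the others unchanged. Hence each inner sum vanishes identically, and all $c_{ab}$ are zero.
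\end{proof}

By Lemma~\ref{L:independent}, we can choose the $c_{abl}$ so that $f$ is not identically zero and has $n_1n_2m-1$ distinct zeros in $[-1,1]$. Multiplying all $c_{abl}$ by a small positive number does not move these zeros, and makes the trace norm of the matrix of \eqref{E:example} at most $M$ on $D_2$.

Let $\mu$ be the largest of the numbers $M/\pi$, $n(k+1)$ and $n_1n_2m$. Since $\mu\geq2$, one of the three examples has at least $\mu-1\geq\mu/2$ zeros. Since $n^2\leq\frac92n_1n_2$, we have $n^2m+nk+M\leq(\frac92+1+\pi)\mu\leq9\mu$. This proves Theorem~\ref{T:optimal}.

\end{document}
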